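# Satellite knots and the unspecialized knot Floer complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every satellite knot with winding number $w$ and nontrivial companion has unknotting number at least $w$. The same bound holds for the fusion number of a ribbon satellite, and there it is sharp. The proof deforms the bordered invariant of the companion. We also construct topologically slice knots with $\varepsilon=0$ and $\Upsilon\neq0$. So, the unspecialized knot Floer complex carries concordance information which is lost on setting $UV=0$.

**Contents.** 1. Introduction. 2. Knot complements and the torus algebra. 3. Deforming the type $D$ structure. 4. Torsion in the Floer homology of satellites. 5. Knots with $\varepsilon=0$ and $\Upsilon\neq0$.

## 1. Introduction

Heegaard Floer theory gives a knot complement invariants of two sizes:

- The smaller is $\widehat{\mathit{CFD}}$, a type $D$ structure over the torus algebra of Lipshitz, Ozsváth and Thurston [LOT1]. It is computed from the quotient $C(K)/(UV)$ of the knot Floer complex.
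- The larger is the unspecialized invariant. It appears as the complex $C(K)$ itself, over $\mathbb F_2[U,V]$, and as a module [LOT3] over the weighted torus algebra of [LOT2].

The weighted algebra was built in order to cut the larger invariant along tori. This raises two questions. What does the existence of the larger invariant force on the smaller one? And what does it see that the smaller one misses? We give an answer to each, using satellite knots. The unspecialized theory enters through $C(K)$, so no pairing theorem for weighted modules is needed.

Let $\operatorname{Ord}(K)$ be the least $m$ such that $U^m$ annihilates the torsion in $\mathit{HFK}^-(K)$.

**Theorem 1.1.** *Let $K\subset S^3$ be a nontrivial knot and $P$ any pattern, with winding number $w\geq0$. Then*
$$\operatorname{Ord}(P(K))\geq w\cdot\max\{1,\operatorname{Ord}(K)-1\}.$$

**Corollary 1.2.** *With the same hypotheses:*

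1. *The unknotting number of $P(K)$ is at least $w$.*
2. *If $P(K)$ is ribbon, its fusion number is at least $w$.*
3. *At least $w-1$ crossing changes are needed to turn $P(K)$ into an alternating knot, and the Turaev genus of $P(K)$ is at least $w-1$.*

Scharlemann and Thompson showed that a satellite knot with nonzero winding number has unknotting number at least $2$ [ST]. Hom, Lidman and Park conjectured the lower bound $w+1$, and proved the bound $w$ for cables and iterated cables [HLP]. They combined the torsion bound of Alishahi and Eftekhary [AE] with the cabling formula of Hanselman and Watson [HW].

We follow them in using torsion, but need no formula for the pattern. Instead, we deform the bordered invariant of $K$ over a line with coordinate $c$. The Floer homology of the satellite then acquires torsion along a curve such as $U^w=c$. This can be seen after inverting $U$, when the pattern is visible only through its winding number. At $c=0$ the $w$ roots collide and leave torsion of order at least $w$. The deformation is an algebraic relative of resolving crossings of the immersed curves of Hanselman, Rasmussen and Watson [HRW].

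Corollary 1.2 falls one short of the Hom–Lidman–Park conjecture, although Theorem 1.1 gives the conjecture when $w>0$ and $\operatorname{Ord}(K)\geq3$. Torsion order cannot do better in general; see Remark 4.2.

For the second question, recall that Hom's invariant $\varepsilon(K)$ vanishes exactly when $C(K)/(UV)$ is locally equivalent to the complex of the unknot [H1, DHST]. In that case $\tau$, $\nu$ and the homomorphisms $\varphi_j$ of [DHST] all vanish. The invariant $\Upsilon$ of Ozsváth, Stipsicz and Szabó uses all of $C(K)$. Hom found a knot with $\Upsilon=0$ and $\varepsilon\neq0$ [H2]. In the other direction, [OSS] gives an abstract complex with $\varepsilon=0$ and $\Upsilon\neq0$, and leaves open whether a knot can behave this way.

**Theorem 1.3.** *For every $N$ there is a topologically slice knot $J\subset S^3$ with $\varepsilon(J)=0$ and $\min_t\Upsilon_J(t)\leq-N$. Further, $\Upsilon$ maps the group of concordance classes of topologically slice knots with $\varepsilon=0$ onto a free abelian group of infinite rank.*

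In particular, the slice genus and the correction term of $+1$ surgery are unbounded among knots with $\varepsilon=0$.

Section 2 collects the bordered background. Section 3 constructs the deformation, and Section 4 deduces Theorem 1.1 and Corollary 1.2. Section 5, which does not use Sections 3 and 4, proves Theorem 1.3.

## 2. Knot complements and the torus algebra

Write $\mathbb F=\mathbb F_2$ and $R=\mathbb F[U,V]$, and let $O$ be the unknot.

### 2.1. Knot Floer complexes

For a knot $K$ in an integer homology sphere, $C(K)$ is a finitely generated, free, bigraded complex over $R$. The bidegrees of $U$, $V$ and $\partial$ are $(-2,0)$, $(0,-2)$ and $(-1,-1)$. The Alexander grading is half the difference of the two gradings. Mirroring $K$ dualizes $C(K)$.

For $K\subset S^3$,
$$\mathit{HFK}^-(K)=H_*(C(K)/V)\cong\mathbb F[U]\oplus\bigoplus_{i=1}^k\mathbb F[U]/(U^{\ell_i}),$$
and $H_*(C(K)/U)$ has the same form, with the same exponents. Thus $\operatorname{Ord}(K)=\max\ell_i$. It is unchanged by mirroring or reversing $K$. It is positive if $K\neq O$, since knot Floer homology detects the genus [OS2]. The largest Alexander grading of a homogeneous non-torsion element of $\mathit{HFK}^-(K)$ is $-\tau(K)$.

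We take $C(K)$ to be reduced, so that $H=C(K)/(U,V)$ is $\widehat{\mathit{HFK}}(K)$ and
$$\partial=U\Phi+V\Psi+(\text{terms of degree at least }2).$$
The maps $\Phi$ and $\Psi$ change the Alexander grading on $H$ by $+1$ and $-1$. The quadratic part of $\partial^2=0$ says that
$$\Phi^2=\Psi^2=0,\qquad \Phi\Psi=\Psi\Phi.\tag{2.1}$$
The last relation is the coefficient of $UV$. It is the only input from the unspecialized theory in Theorem 1.1.

A *horizontal basis* is a homogeneous basis $\eta_0,\eta_1,\eta_1',\dots,\eta_k,\eta_k'$ of $C(K)$ such that, modulo $V$, we have $\partial\eta_0=0$ and each $\partial\eta_i$ is a power of $U$ times $\eta_i'$. A *vertical basis* $\xi_0,\xi_i,\xi_i'$ is defined by exchanging $U$ and $V$. We use the same letters for the images in $H$. The Alexander gradings of $\xi_0$ and $\eta_0$ are $\tau(K)$ and $-\tau(K)$.

### 2.2. Type $D$ structures

The torus algebra has idempotents $\iota_0,\iota_1$ and chords $\rho_I$, for $I\in\{1,2,3,12,23,123\}$. A type $D$ structure with coefficients in $\mathbb F$ or $\mathbb F[c]$ is a finitely generated free module $N=N^0\oplus N^1$ with coefficient maps $D_\emptyset$ and $D_I$, compatible with the idempotents. They satisfy
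$$\sum_{I=I'I''}D_{I''}D_{I'}=0\tag{2.2}$$
for each $I$, including $I=\emptyset$. Here either of the strings $I'$, $I''$ may be empty. The structure is *bounded* if all sufficiently long composites of coefficient maps vanish.

**Theorem 2.3** ([LOT1, Theorems 11.26 and A.11]). *Fix a horizontal and a vertical basis for $C(K)$. The invariant $\widehat{\mathit{CFD}}$ of the $n$-framed complement of $K$ is homotopy equivalent to the following structure $N(K,n)$. The space $N^0$ is $H$. The space $N^1$ and the coefficient maps are given by chains:*

- *If $\partial\xi_i=V^\ell\xi_i'$ modulo $U$, a chain*
$$\xi_i\xrightarrow{D_1}\kappa^i_1\xleftarrow{D_{23}}\cdots\xleftarrow{D_{23}}\kappa^i_\ell\xleftarrow{D_{123}}\xi_i'.$$
- *If $\partial\eta_i=U^\ell\eta_i'$ modulo $V$, a chain*
$$\eta_i\xrightarrow{D_3}\lambda^i_1\xrightarrow{D_{23}}\cdots\xrightarrow{D_{23}}\lambda^i_\ell\xrightarrow{D_2}\eta_i'.$$
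- *With $m=|n-2\tau(K)|$, one further chain:*
$$\begin{aligned}
&\xi_0\xrightarrow{D_1}\gamma_1\xleftarrow{D_{23}}\cdots\xleftarrow{D_{23}}\gamma_m\xleftarrow{D_3}\eta_0&&\text{if }n<2\tau(K),\\
&\xi_0\xrightarrow{D_{12}}\eta_0&&\text{if }n=2\tau(K),\\
&\xi_0\xrightarrow{D_{123}}\gamma_1\xrightarrow{D_{23}}\cdots\xrightarrow{D_{23}}\gamma_m\xrightarrow{D_2}\eta_0&&\text{if }n>2\tau(K).
\end{aligned}$$

*The maps $D_1$, $D_{12}$ and $D_{123}$ are specified on the vertical basis, and $D_3$ on the horizontal basis. All values not shown are zero.*

**Lemma 2.4.** *The structure $N(K,n)$ is bounded if $n<2\tau(K)$. It is also bounded if $n>2\tau(K)$ and $\tau(K)\neq0$.*

*Proof.* A sequence of arrows can enter $N^0$ only through $D_2$, and $D_3D_2=0$. In the first case, every other arrow out of $N^0$ leads to a chain that cannot be left. In the second case one can also pass through the $\gamma_j$ to $\eta_0$. This cannot be repeated, because $\eta_0$ and $\xi_0$ have different Alexander gradings. ∎

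### 2.3. Patterns

Fix a pattern $P$ and a framing $n$. Parametrize the solid torus containing $P$ so that it glues to the $n$-framed complement to give $P(K)\subset S^3$. Choose an admissible bordered diagram for $P$, with a basepoint $z$ at the boundary and a second basepoint $z'$. Let $M$ be its module $\mathit{CFA}^-$, in which a domain $B$ is counted with weight $U^{n_{z'}(B)}$. It is bounded, and finitely generated and free over $\mathbb F[U]$. The pairing theorem [LOT1, Theorem 11.19] gives
$$\mathit{HFK}^-(P(K))\cong H_*(M\boxtimes N(K,n)).\tag{2.5}$$

Let $M_w$ be the module over $\mathbb F[U^{\pm1}]$ with one generator $x$, in idempotent $\iota_0$, and operations
$$m_{3+j}(x,\rho_3,\underbrace{\rho_{23},\dots,\rho_{23}}_{j},\rho_2)=U^{w(j+1)}x.$$
For bounded $N$, the complex $M_w\boxtimes N$ is $N^0[U^{\pm1}]$ with differential
$$D_\emptyset+\sum_{j\geq0}U^{w(j+1)}D_2D_{23}^jD_3.\tag{2.6}$$

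**Lemma 2.7.** *If $P$ has winding number $w$ and is suitably oriented, then $M[U^{-1}]$ is homotopy equivalent to $M_w$. If $w=0$, either orientation will do.*

*Proof.* Let $n_3(B)$ be the multiplicity of a domain $B$ along the arc $\rho_3$. The group of periodic domains is infinite cyclic. It has a generator which represents the meridian disk and has $n_3=1$. The multiplicity of this generator at $z'$ is the intersection number of $P$ with the disk, and we orient $P$ so that it is $w$.

Then $n_{z'}-wn_3$ is additive and vanishes on periodic domains. Any two generators are joined by a domain, since the solid torus has only one $\mathrm{spin}^c$ structure. So, there is an integer-valued function $A$ on the generators with
$$n_{z'}(B)-wn_3(B)=A(\mathbf y)-A(\mathbf x)\qquad\text{for all }B\in\pi_2(\mathbf x,\mathbf y).$$
In the basis $U^{A(\mathbf x)}\mathbf x$, the domain $B$ has weight $U^{wn_3(B)}$. Hence $M[U^{-1}]$ is obtained from $M|_{U=1}$ by extending scalars to $\mathbb F[U^{\pm1}]$ and twisting by the automorphism $\rho_3\mapsto U^w\rho_3$ of the algebra.

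These operations preserve homotopy equivalences. The module $M|_{U=1}$ is $\widehat{\mathit{CFA}}$ of the solid torus, which is homotopy equivalent to $M_w|_{U=1}$ by [LOT1, Lemma 11.22]. The result follows. ∎

Consequently, for bounded $N$ there is an isomorphism
$$H_*(M\boxtimes N)[U^{-1}]\cong H_*(M_w\boxtimes N),\tag{2.8}$$
natural in $N$.

## 3. Deforming the type $D$ structure

**Proposition 3.1.** *Let $K$ be nontrivial and put $r=\max\{1,\operatorname{Ord}(K)-1\}$. After possibly replacing $K$ by its mirror, there is a bounded type $D$ structure $\widetilde N$ over $\mathbb F[c]$ such that:*

1. *$\widetilde N/c\widetilde N=N(K,2\tau(K)-2)$.*
2. *For each $w>0$, the torsion submodule of the $\mathbb F[U^{\pm1},c]$-module $H_*(M_w\boxtimes\widetilde N)$ is nonzero and is annihilated by $U^{wr}+c$.*

When $\operatorname{Ord}(K)=1$ we will need well-chosen bases.

**Lemma 3.2.** *Suppose $\operatorname{Ord}(K)=1$. After possibly replacing $K$ by its mirror, there are horizontal and vertical bases whose images in $H$ satisfy one of the following.*

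- **(a)** *For some $b\in H$,*
$$\eta_1=\xi_1=b,\qquad\eta_1'=\xi_2=\Phi b,\qquad\eta_2=\xi_1'=\Psi b,\qquad\eta_2'=\xi_2'=\Phi\Psi b,$$
*and the remaining elements of the two bases span the same subspace.*
- **(b)** *We have $\eta_i=\xi_i$ for all $i\geq1$, $\eta_1'=\xi_0$, and $\ker\Phi=\ker\Psi$.*

*Proof.* All $\ell_i$ equal $1$, so $C(K)/V$ is isomorphic to $(H[U],U\Phi)$ by an isomorphism inducing the identity on $H$. Thus any homogeneous basis of $H$ with $\Phi\eta_0=0$ and $\Phi\eta_i=\eta_i'$ lifts to a horizontal basis. The same holds for $\Psi$ and vertical bases. Both $\Phi$ and $\Psi$ have rank $k\geq1$, and $\dim H=2k+1$.

By (2.1), $H$ is a bigraded module over the exterior algebra on $\Phi$ and $\Psi$. If $\Phi\Psi b\neq0$ for some homogeneous $b$, then $b$ generates a free submodule. This is a direct summand, since the exterior algebra is self-injective. Choosing both bases compatibly with the splitting gives (a).

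Now suppose $\Phi\Psi=0$. The maps $\Phi$ and $\Psi$ cannot have both the same kernel and the same image. If they did, they would induce isomorphisms of different degrees between two nonzero, finite-dimensional graded spaces. Mirroring transposes $\Phi$ and $\Psi$, so we may assume their images differ.

Then $\operatorname{im}\Phi+\operatorname{im}\Psi$ has dimension at least $k+1$ and lies in both kernels. So it equals both kernels. Let $\eta_i=\xi_i$, for $1\leq i\leq k$, be a homogeneous basis of a complement, ordered so that $\Phi\eta_1\notin\operatorname{im}\Psi$. Take $\xi_0=\Phi\eta_1$, and let $\eta_0$ be a homogeneous element of $\ker\Phi\smallsetminus\operatorname{im}\Phi$. This gives (b). ∎

*Proof of Proposition 3.1.* With this framing, the last chain of Theorem 2.3 is
$$\xi_0\xrightarrow{D_1}\gamma_1\xleftarrow{D_{23}}\gamma_2\xleftarrow{D_3}\eta_0.$$
The coefficient maps of $\widetilde N$ will be $D_I+cE_I$, and we list only the nonzero values of the $E_I$. Write $s=U^w$. In each case, the differential (2.6) will send $\eta_0$ and every $\eta_i'$ to zero. It will send $\eta_i$ to $s^{\ell_i}\eta_i'$ except where indicated.

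*Case 1: $\operatorname{Ord}(K)=\ell\geq2$.* Order the horizontal basis so that $\ell_1=\ell$, and set
$$E_2(\lambda^1_1)=\eta_1'.$$
The only new composites in (2.2) are $E_2D_1$ and $D_3E_2$, and both vanish. The new arrow is a shortcut along an existing directed chain, so $\widetilde N$ is bounded. The differential (2.6) sends
$$\eta_1\mapsto s(s^{\ell-1}+c)\,\eta_1'.$$

In the other two cases $\operatorname{Ord}(K)=1$, and we abbreviate $\kappa^i=\kappa^i_1$ and $\lambda^i=\lambda^i_1$.

*Case 2: alternative (a) holds.* The elements $b,\Phi b,\Psi b,\Phi\Psi b,\kappa^1,\kappa^2,\lambda^1,\lambda^2$ span a direct summand, on which
$$\begin{aligned}
D_1&:\ b\mapsto\kappa^1,\quad\Phi b\mapsto\kappa^2,&\qquad D_{123}&:\ \Psi b\mapsto\kappa^1,\quad\Phi\Psi b\mapsto\kappa^2,\\
D_3&:\ b\mapsto\lambda^1,\quad\Psi b\mapsto\lambda^2,&\qquad D_2&:\ \lambda^1\mapsto\Phi b,\quad\lambda^2\mapsto\Phi\Psi b.
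\end{aligned}$$
Set
$$E_\emptyset(b)=\Phi b,\qquad E_\emptyset(\Psi b)=\Phi\Psi b,\qquad E_\emptyset(\kappa^1)=\kappa^2.$$
This map squares to zero and commutes with $D_1$ and $D_{123}$. Its composites with $D_2$ and $D_3$, in either order, vanish. So (2.2) holds. Every arrow moves to the right in the list
$$b,\ \Psi b,\ \lambda^1,\ \lambda^2,\ \Phi b,\ \Phi\Psi b,\ \kappa^1,\ \kappa^2,$$
so $\widetilde N$ is bounded. The differential (2.6) sends $\eta_i\mapsto(s+c)\eta_i'$ for $i=1,2$.

*Case 3: alternative (b) holds.* Using the vertical basis of $N^0$, set
$$E_\emptyset(\xi_1)=\xi_0,\qquad E_\emptyset(\kappa^1)=\gamma_1,\qquad E_1(\xi_1')=\gamma_2.$$
Note that $E_\emptyset$ vanishes on $Z=\ker\Psi=\ker\Phi$, which contains the image of $D_2$. No two of the new arrows are composable, so (2.2) has no terms in $c^2$. The terms linear in $c$ are as follows.

- For $I=1$, the maps $D_1E_\emptyset$ and $E_\emptyset D_1$ cancel. Each sends $\xi_1$ to $\gamma_1$ and kills the rest of the vertical basis.
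- For $I=123$, the maps $E_\emptyset D_{123}$ and $D_{23}E_1$ cancel. Each sends $\xi_1'$ to $\gamma_1$ and kills the rest. The third term, $D_{123}E_\emptyset$, is zero.
- For $I=3$, we have $E_\emptyset D_3=0$. Also $D_3E_\emptyset=0$, because $\xi_0=\eta_1'$.
- For $I=2,12,23$, each of $E_\emptyset D_2$, $D_2E_\emptyset$, $D_2E_1$, $E_\emptyset D_{23}$ and $D_{23}E_\emptyset$ is zero.

Every arrow moves to the right in the list
$$\{\xi_i\}_{i\geq1},\ \{\lambda^i\},\ Z,\ \{\kappa^i\},\ \gamma_2,\ \gamma_1,$$
so $\widetilde N$ is bounded. The differential (2.6) sends $\eta_1\mapsto(s+c)\eta_1'$.

Since $s$ is a unit, in all three cases $H_*(M_w\boxtimes\widetilde N)$ is the direct sum of a free module of rank one and one or two copies of $\mathbb F[U^{\pm1},c]/(s^r+c)$. ∎

## 4. Torsion in the Floer homology of satellites

**Lemma 4.1.** *Let $X$ be a finitely generated free differential module over $\mathbb F[U,c]$, and let $d\geq1$. Suppose the torsion submodule of $H_*(X)[U^{-1}]$ is nonzero and is annihilated by $U^d+c$. If $U^m$ annihilates the $U$-power torsion in $H_*(X/cX)$, then $m\geq d$.*

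*Proof.* Let $T$ be the torsion submodule of $H_*(X)$. Since $H_*(X)/T$ is torsion-free, there are injections
$$T/cT\hookrightarrow H_*(X)/cH_*(X)\hookrightarrow H_*(X/cX).$$
The module $T$ is finitely generated, so it is annihilated by $U^a(U^d+c)$ for some $a$. Thus $T/cT$ is annihilated by a power of $U$, and hence by $U^m$. That is, $U^mT\subset cT$.

Let $\overline T$ be the image of $T$ in $T[U^{-1}]$. On it, $c$ acts as $U^d$. So $\overline T$ is a nonzero, finitely generated, torsion-free $\mathbb F[U]$-module with $U^m\overline T\subset U^d\overline T$. This forces $m\geq d$. ∎

*Proof of Theorem 1.1.* Assume $w>0$. Mirroring both $K$ and $P$, or reversing $P$, changes neither side of the inequality. So we may apply Proposition 3.1, and Lemma 2.7 with the framing $2\tau(K)-2$.

Let $X=M\boxtimes\widetilde N$. By (2.5), $H_*(X/cX)=\mathit{HFK}^-(P(K))$. By (2.8) and Proposition 3.1, $X$ satisfies the hypothesis of Lemma 4.1 with $d=wr$. ∎

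*Proof of Corollary 1.2.* Two knots related by a crossing change have $\mathbb F[U]$-module maps between their groups $\mathit{HFK}^-$, in both directions, with both composites equal to $U$ [AE]. So a crossing change alters $\operatorname{Ord}$ by at most $1$. This gives (1). The fusion number of a ribbon knot is at least $\operatorname{Ord}$ [JMZ], which gives (2).

For (3), a summand $\mathbb F[U]/(U^\ell)$ gives two generators of $\widehat{\mathit{HFK}}$ on which the difference between the Maslov and Alexander gradings takes values $\ell-1$ apart. This difference is constant for alternating knots [OS1], so they have $\operatorname{Ord}\leq1$. In general its values differ by at most the Turaev genus [Lo]. ∎

**Remark 4.2.** Hom, Kang and Park showed that the $(w,1)$-cable of a ribbon knot of fusion number one has fusion number $w$ [HKP]. So the bound $\operatorname{Ord}(P(K))\geq w$ and part (2) of Corollary 1.2 are sharp for every $w\geq1$.

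## 5. Knots with $\varepsilon=0$ and $\Upsilon\neq0$

The examples come from patterns $P_n$ of winding number zero. We will see that $\varepsilon(P_n(K))$ vanishes whenever $\tau(K)<0$, while for large $n$ the function $\Upsilon_{P_n(K)}$ detects the invariant $V_1(K)$.

### 5.1. Cobordism maps and $\Upsilon$

For $t\in[0,1]$ and $\zeta\in C(K)[U^{-1},V^{-1}]$, expand $\zeta$ in a homogeneous basis of $C(K)$. Let $v_t(\zeta)$ be the minimum of $(2-t)a+tb$ over the monomials $U^aV^b$ that occur, with $v_t(0)=\infty$. An $R$-linear map between knot complexes does not decrease $v_t$. For $K\subset S^3$ we have [OSS, Liv]
$$\Upsilon_K(t)=\max\{v_t(\zeta):\zeta\text{ is a cycle of bidegree }(0,0)\text{ and }[\zeta]\neq0\}.\tag{5.1}$$
For small $t$, $\Upsilon_K(t)=-\tau(K)t$.

For $j\geq0$, the number $V_j(K)$ is the least $a$ such that $U^aV^{a+j}\zeta\in C(K)$ for some cycle $\zeta$ as in (5.1). Thus $V_0\geq V_1$, and
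$$\Upsilon_K(t)\geq-2V_j(K)-jt.\tag{5.2}$$

Attaching 2-handles in the complement of a knot gives a homogeneous $R$-linear chain map of knot complexes, for each $\mathrm{spin}^c$ structure on the cobordism. All three-manifolds below are integer homology spheres. We use these properties, from work of Zemke [Z1, Z2, Z3].

- **(C1)** The bidegree depends only on the intersection form, the first Chern class, and the linking numbers of the knot with the attaching circles.
- **(C2)** Setting $V=1$ recovers the Ozsváth–Szabó map on $\mathit{CF}^-$.
- **(C3)** Attaching two sets of handles in either order gives homotopic composites.
- **(C4)** Under the Künneth equivalence $C(K_1\#K_2)\simeq C(K_1)\otimes_RC(K_2)$, handles attached in the second summand induce a map homotopic to $\mathrm{id}\otimes F$, where $F$ is their map on $C(K_2)$.

Property (C4) follows from the composition law, since the Künneth equivalence is itself a cobordism map [Z3].

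Write $K\succeq K'$ if $K'$ is obtained from $K$ by a sequence of $(-1)$-surgeries on unknots having linking number zero with the knot. Changing a positive crossing to a negative one is an example. The cobordism is a blow-up of a product. A $\mathrm{spin}^c$ structure with $c_1=\pm1$ on each exceptional sphere gives a map $C(K)\to C(K')$ of bidegree $(0,0)$, which is a quasi-isomorphism after inverting $U$ and $V$. So
$$K\succeq K'\quad\Longrightarrow\quad\Upsilon_K\leq\Upsilon_{K'}\ \text{ and }\ \tau(K)\geq\tau(K').\tag{5.3}$$
These surgeries preserve the Seifert framing. Hence $K\succeq K'$ also implies $Q(K)\succeq Q(K')$ for every pattern $Q$.

**Lemma 5.4.** *The trace of $+1$ surgery on $K$ has a $\mathrm{spin}^c$ structure $\mathfrak s$ for which the image $y\in\mathit{HF}^-(S^3_1(K))$ of the generator of $\mathit{HF}^-(S^3)$ satisfies $U^ay\neq0$ for $0\leq a<V_1(K)$.*

*Proof.* Use the integer surgery formula [OS3], in its minus version [MO]. It describes $\mathit{HF}^-(S^3_1(K))$ as the homology of a cone $\prod A_j\to\prod B_j$, and identifies the cobordism maps with the inclusions of the $B_j$. Take the structure corresponding to $B_1$. The two maps into $H_*(B_1)=\mathbb F[U]$ come from $A_1$ and $A_0$. Their images are generated by $U^{V_1}$ and $U^{V_0}$, and $V_0\geq V_1$. ∎

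### 5.2. The patterns

For $n\geq1$, let $L_n$ be the plat closure of the pure four-strand braid
$$\sigma_2^{2n}(\sigma_1^{-2}\sigma_2^{-2})^n.$$
Call the component formed by the first two strands $\alpha$, and the other component $\beta$. Orient them so that adjacent strands are antiparallel. Up to orientation, these are among the two-bridge L-space links of Y. Liu [Liu]. Satellites defined by such links are studied in [CZZ], but we need only three elementary properties.

- **(L1)** Both components are unknots, and their linking number is zero.
- **(L2)** Each factor $\sigma_1^{-2}$ consists of two positive self-crossings of $\alpha$. Let $e_1,\dots,e_n$ be crossing circles at these factors. Then $(-1)$-surgery on the $e_i$ deletes the factors and turns $L_n$ into the unlink.
- **(L3)** Attach an oriented band between the second and third strands, just after $\sigma_2^{2n}$. The result is the two-bridge knot with fraction $(2n+1)/2n$. Once the twists $\sigma_2^{2n}$ are undone its diagram is positive, so it is $T=T_{2,2n+1}$. Surgery on the $e_i$ unknots $T$.

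Given $K\subset S^3$, let $Y=S^3_1(K)$ and let $K^*\subset Y$ be the dual knot. Put $L_n$ in a ball in $Y$ and form $k^*=K^*\#\beta$. This knot is isotopic to $K^*$, so $(-1)$-surgery on it gives $S^3$. Let $P_n(K)$ be the image of $\alpha$.

Integer surgery on a connected sum is the union of the two knot exteriors. Here, the exterior of $K$ is glued to the solid torus $S^3\smallsetminus\beta$, with the longitude of $\beta$ going to the meridian of $K$ and the meridian of $\beta$ going to the $+1$ framing of $K$. So $P_n(K)$ is a satellite of $K$ by a pattern $P_n$ that does not depend on $K$. By (L1), $P_n$ has winding number zero.

When $K=O$, the knot $P_n(O)$ is obtained from the unknot $\alpha$ by $(-1)$-surgery on $\beta$. Together with (L2), this gives
$$P_n(K)\succeq O\succeq P_n(O)\qquad\text{for every }K.\tag{5.5}$$

**Lemma 5.6.** *There is a link $J\cup k\cup e_1\cup\dots\cup e_n\subset S^3$ such that:*

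1. *$J$ is isotopic to $P_n(K)$, $k$ is isotopic to $K$, and $\operatorname{lk}(J,k)=\pm1$.*
2. *The $e_i$ bound disjoint crossing disks for $J$ which miss $k$, and $(-1)$-surgery on them unknots $J$.*
3. *After $+1$ surgery on $k$, the knot $J$ becomes $K^*\#T\subset Y$, with the $e_i$ lying in the second summand as in (L3).*

*Proof.* Let $k\subset S^3$ be the dual of $k^*$. Obtain $J$ by sliding $\alpha$ over $k^*$ along the band of (L3). In $S^3$ this slide is an isotopy in the complement of the $e_i$. Since $\operatorname{lk}(\alpha,k^*)=0$, the knot $J$ is homologous in the complement of $k$ to a meridian of $k$, up to sign. This proves (1) and (2).

In $Y$, once $k^*$ is forgotten, $J$ is the band sum of $\alpha$ with a copy of $K^*\#\beta$. This proves (3). ∎

### 5.3. Vanishing of $\varepsilon$

**Lemma 5.7.** *If $P$ has winding number zero and $\tau(K)<0$, then $\tau(P(K))\leq\tau(P(O))$.*

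*Proof.* The structure $N(K,0)$ is bounded, by Lemma 2.4. Its last chain has length $m=-2\tau(K)\geq2$ and ends with
$$\gamma_{m-1}\xrightarrow{D_{23}}\gamma_m\xrightarrow{D_2}\eta_0.$$
A bounded model for $N(O,0)$ is the structure $N'$ with generators $y,p,q$ and
$$\delta^1y=\rho_1\otimes p,\qquad\delta^1q=1\otimes p+\rho_2\otimes y,\qquad\delta^1p=0.$$
Indeed, cancelling $q$ with $p$ leaves $\delta^1y=\rho_{12}\otimes y$. Define $f\colon N'\to N(K,0)$ by
$$f(y)=\rho_3\otimes\gamma_m,\qquad f(q)=1\otimes\gamma_{m-1},\qquad f(p)=0.$$
This is a homomorphism. On $y$ the relation is $\rho_3\rho_2=0$, and on $q$ two copies of $\rho_{23}\otimes\gamma_m$ cancel.

The homologies of $M_0\boxtimes N'$ and $M_0\boxtimes N(K,0)$ are free of rank one, generated by $x\otimes y$ and $x\otimes\eta_0$. The map induced by $f$ sends the first to the second, through the operation $m_3(x,\rho_3,\rho_2)$. By (2.5) and (2.8), $f$ therefore induces a map
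$$\mathit{HFK}^-(P(O))\to\mathit{HFK}^-(P(K))$$
which takes non-torsion elements to non-torsion elements.

Since $P$ has a Seifert surface inside the solid torus, the Alexander grading of a generator $\mathbf x\otimes\mathbf y$ of the pairing depends only on $\mathbf x$, and not on $\mathbf y$ or the companion; see [Le, Proposition 2.2]. Up to a constant, it is the function $A$ in the proof of Lemma 2.7. The operations on $M$ preserve this grading, so the map induced by $f$ does too. Hence $-\tau(P(K))\geq-\tau(P(O))$. ∎

**Proposition 5.8.** *If $\tau(K)<0$, or if $K=O$, then $\varepsilon(P_n(K))=0$.*

*Proof.* Put $J=P_n(K)$. Let $Q$ be the identity pattern or the $(2,\pm1)$-cable, so that $Q(O)=O$. Apply (5.3) and (5.5), and Lemma 5.7 for the composite pattern $Q\circ P_n$. We get
$$0\leq\tau(Q(J))\leq\tau(Q(P_n(O)))\leq0.$$
Thus $\tau(J)=\tau(J_{2,1})=\tau(J_{2,-1})=0$.

By Hom's cabling formula [H1, Theorem 1], if $\varepsilon(J)=\pm1$ then $\tau(J_{2,q})=2\tau(J)+(q\mp1)/2$. This cannot vanish for both $q=1$ and $q=-1$. ∎

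### 5.4. Non-vanishing of $\Upsilon$

**Proposition 5.9.** *For each knot $K$ with $V_1(K)>0$ there is a constant $B\geq1$ such that, for all $n\geq1$ and $t\in[0,1]$,*
$$\Upsilon_{P_n(K)}(t)\leq\max\{B-nt,\ -2V_1(K)+Bt\}.$$

*Proof.* Use the link of Lemma 5.6. Attach a $+1$-framed handle along $k$, with the structure $\mathfrak s$ of Lemma 5.4. Attach $(-1)$-framed handles along the $e_i$, with the structure used for (5.3). By (C3) and (C4), we obtain a square
$$\begin{array}{ccc}
C(J)&\xrightarrow{\ \ F\ \ }&C(O)=R\\
{\scriptstyle G}\big\downarrow&&\big\downarrow{\scriptstyle G_0}\\
C(K^*)\otimes C(T)&\xrightarrow{\ \mathrm{id}\otimes F_T\ }&C(K^*)
\end{array}$$
which commutes up to a homogeneous $R$-linear homotopy $h$.

The map $F_T\colon C(T)\to R$ has bidegree $(0,0)$. The two gradings of every generator of the staircase complex of $T_{2,2n+1}$ add up to $-2n$. So $F_T$ takes values in $(U,V)^n$, and $\mathrm{id}\otimes F_T$ raises $v_t$ by at least $nt$.

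Put $g=G_0(1)$. By (C1), there are at most two possibilities for the bidegree of $g$, and they do not depend on $n$. Fix a homogeneous basis of $C(K^*)$. After inverting $U$ and $V$, each bidegree is finite-dimensional. Choose $B_0$, independent of $n$, so that $|a|,|b|\leq B_0$ for every monomial $U^aV^b$ occurring in the bidegree of $g$, or in that bidegree plus $(1,1)$. Set $B=2B_0+V_1(K)$.

Choose a cycle $\zeta$ attaining the maximum in (5.1) for $J$. Then $F(\zeta)=1$, so
$$g=(\mathrm{id}\otimes F_T)G(\zeta)+\partial h(\zeta).$$
Suppose $\Upsilon_J(t)>B-nt$. The first term on the right then has $v_t>2B_0$. A nonzero element of its bidegree has $v_t\leq2B_0$, so this term is zero and $g=\partial h(\zeta)$.

Let $-a$ be the least exponent of $U$ in $h(\zeta)$. Setting $V=1$ and using (C2), we see that $U^{\max(a,0)}$ annihilates the class $y$ of Lemma 5.4. Hence $a\geq V_1(K)$. Therefore
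$$\Upsilon_J(t)=v_t(\zeta)\leq v_t(h(\zeta))\leq-(2-t)V_1(K)+tB_0\leq-2V_1(K)+Bt.\qquad∎$$

**Example 5.10.** The knot $K=8T_{2,3}\,\#-3T_{3,4}$ has $\tau(K)=-1$ and $\Upsilon_K(1)=-2$. By (5.2), $V_1(K)\geq1$. So for all large $n$, the knot $P_n(K)$ has $\varepsilon=0$ and $\Upsilon\neq0$.

*Proof of Theorem 1.3.* The image under $\Upsilon$ of the group of topologically slice knots has infinite rank [OSS]. So there is a topologically slice knot $K_0$ with $\tau(K_0)=0$ and $\Upsilon_{K_0}(t_0)<0$ for some $t_0\in(0,1]$. Let $W$ be the positive untwisted Whitehead double of $T_{2,3}$, which is topologically slice and has $\tau=1$.

Put $K=mK_0\,\#-W$. It is topologically slice and has $\tau(K)=-1$. We may assume $N\geq1$, and by (5.2) we have $V_1(K)\geq N$ when $m$ is large. Define
$$J_n=P_n(K)\,\#-P_n(O).$$
This knot is topologically slice, since satellite operations preserve topological concordance. The knots with $\varepsilon=0$ form a subgroup of the concordance group [H1], so $\varepsilon(J_n)=0$ by Proposition 5.8.

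By (5.3) and (5.5), $\Upsilon_{P_n(O)}=0$. Fix any $t\in(0,1/B]$. Proposition 5.9 then gives
$$\Upsilon_{J_n}(t)\leq-2N+1\leq-N\qquad\text{for all sufficiently large }n.$$
This proves the first statement.

Each $\Upsilon_{J_n}$ vanishes near $t=0$, because $\tau(J_n)=0$. If these functions spanned a group of finite rank, they would all vanish on a common interval $[0,t_1]$ with $t_1>0$. This contradicts the last display, so the image of $\Upsilon$ has infinite rank. The image is free abelian, since a piecewise linear function vanishing at $0$ is determined by its initial slope and its finitely many slope changes, and for $\Upsilon$ these are integers. ∎
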